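\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newcommand{\F}{\mathbb F_2}
\newcommand{\FF}{\mathbb F_2^\omega}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hom}{Hom}

\title{Quadratic maps which are good for recurrence\\ but not for nice recurrence, and graph codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zelada showed that polynomial maps $p:\FF\to\FF$ with $p(0)=0$ can fail to be good for nice recurrence, already in degree two, and left open whether they are good for recurrence. We prove that in degree two they always are, with a lower bound depending only on the measure of the set. Equivalently, the symmetric-difference form of the density polynomial Hales--Jewett conjecture holds in dimension two. In particular, a family of graphs on $N$ vertices in which no symmetric difference is a clique has density $o(1)$, which answers a question of Alon and Gowers. We also strengthen Zelada's counterexample: in each degree $d\ge2$, nice recurrence fails for sets of every measure $\delta\in(0,1)$, with intersections at most $\delta^{2^d-o(1)}$ as $\delta\to0$.
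\end{abstract}

\tableofcontents

\section{Introduction}

The basic result on polynomial recurrence is due to Furstenberg \cite{Fu} and S\'ark\"ozy \cite{Sa}.

\begin{thm}\label{FS}
If $p\in\mathbb Z[x]$ vanishes at $0$ and $T$ is an automorphism of a probability space $(X,\mathcal A,\mu)$, then every $A$ of positive measure satisfies $\mu(A\cap T^{-p(n)}A)>0$ for infinitely many $n$.
\end{thm}

Let $H$ and $G$ be countably infinite abelian groups. A map $p:H\to G$ is \emph{good for recurrence} if, in every probability preserving system $(X,\mathcal A,\mu,(T^g)_{g\in G})$, every $A$ of positive measure satisfies $\mu(A\cap T^{-p(h)}A)>0$ for infinitely many $h$. It is \emph{good for nice recurrence} if, for every $\epsilon>0$, the same holds with $\mu(A)^2-\epsilon$ in place of $0$.

A conjecture of Bergelson and McCutcheon \cite{BM} implied that all polynomial maps vanishing at zero are good for nice recurrence. Zelada \cite[Theorem A]{Z} disproved it for $H=G=\FF$, the vector space of countably infinite dimension over $\F$. He suggested that his polynomials might still be good for recurrence, and showed that this is equivalent to a weak form of the density polynomial Hales--Jewett conjecture (DPHJ). This paper settles that question in degree two, the first degree in which nice recurrence fails.

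\subsection{Background on polynomial maps and VIP-systems}

A map $p:H\to G$ is a \emph{polynomial of degree at most $d$} if it is annihilated by any $d+1$ of the operators $p\mapsto p(\cdot+h)-p$. Let $\mathcal F$ be the family of non-empty finite subsets of $\mathbb N$. Following \cite{BFM}, a map $v:\mathcal F\to G$ is a \emph{VIP-system of degree at most two} if
\begin{equation}\label{VIP}
v(\alpha\cup\beta\cup\gamma)+v(\alpha)+v(\beta)+v(\gamma)=v(\alpha\cup\beta)+v(\alpha\cup\gamma)+v(\beta\cup\gamma)
\end{equation}
for pairwise disjoint $\alpha,\beta,\gamma$. An example is $v(\alpha)=p(\sum_{i\in\alpha}h_i)$, where $\deg p\le2$, $p(0)=0$ and $h_i\in H$.

\subsection{Statement of the main result}

\begin{thmA}
For every $\delta>0$ there are $N\in\mathbb N$ and $c_\delta>0$ with the following property. Let $v:\mathcal F\to\FF$ be a VIP-system of degree at most two, let $(X,\mathcal A,\mu,(T^\xi)_{\xi\in\FF})$ be a probability preserving system, and let $\mu(A)\ge\delta$. Then some non-empty $\gamma\subseteq\{1,\dots,N\}$ satisfies
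\[
\mu(A\cap T^{-v(\gamma)}A)\ge c_\delta .
\]
Consequently, every polynomial $p:H\to\FF$ of degree at most two with $p(0)=0$ is good for recurrence, and the set $\{h:\mu(A\cap T^{-p(h)}A)\ge c_\delta\}$ is syndetic.
\end{thmA}

In \cite[Section 1.3]{Z} recurrence for these polynomials is proved when $\mu(A)\ge15/32$. Theorem A removes the restriction on the measure. It shows that the quadratic examples of \cite{Z} are good for recurrence although they are not good for nice recurrence.

\subsection{Constraints on the size of the intersections}

The intersections in \cite[Theorem A]{Z} are close to $\delta/2^d$, which is below $\delta^2$ only when $\delta>2^{-d}$. Our second result removes this restriction too.

\begin{thmB}
Let $d\ge2$. There are a polynomial $p:\FF\to\FF$ of degree $d$ with $p(0)=0$, a weakly mixing $\FF$-system, and sets $A_\delta$ of measure $\delta$ for all $\delta\in(0,1)$, such that $\mu(A_\delta\cap T^{-p(\xi)}A_\delta)$ has the same value $m_d(\delta)$ for all $\xi\ne0$, and
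\[
m_d(\delta)<\delta^2\ \ (0<\delta<1),\qquad m_d(\delta)\le\delta/2^d\ \ (\delta\le\tfrac12),\qquad m_d(\delta)\le\delta^{2^d-o(1)}\ \ (\delta\to0).
\]
The bound at $\delta=1/2$ is optimal. For every polynomial $p:\FF\to\FF$ of degree at most $d$ with $p(0)=0$, and every set $A$ of measure $1/2$ in any $\FF$-system, $\sup_{\xi\neq0}\mu(A\cap T^{-p(\xi)}A)\ge2^{-d-1}$.
\end{thmB}

Thus $c_\delta\le\delta^{4-o(1)}$ in Theorem A. Also, the constant $a_d$, which \cite[Corollary C]{Z} determines up to a factor of two, equals $2^{-d-1}$.

\subsection{Connections with DPHJ and with graph codes}

Let $\Sym_N$ be the group of symmetric $N\times N$ matrices over $\F$. Call $A\subseteq\Sym_N$ \emph{free} if no two of its elements differ by $zz^T$ with $z\in\F^N\setminus\{0\}$. Theorem A will be deduced from the following statement.

\begin{thmC}
The largest density $\delta_N$ of a free subset of $\Sym_N$ tends to $0$.
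\end{thmC}

\begin{corD}
Let $\delta>0$, let $N$ be large in terms of $\delta$, and write $[N]=\{1,\dots,N\}$.
\begin{enumerate}
\item[(i)] Among any $\delta2^{N^2}$ subsets of $[N]^2$ there are two whose symmetric difference is $\gamma\times\gamma$ for a non-empty $\gamma\subseteq[N]$.
\item[(ii)] Among any $\delta2^{\binom N2}$ graphs on $[N]$ there are two whose symmetric difference is a clique on at least two vertices.
\end{enumerate}
\end{corD}

Part (i) is the case $d=2$ of the weakening of DPHJ studied in \cite{Z}. Part (ii) goes back to the discussion of Gowers's post \cite{Go}. It is stated as open by Alon \cite[Section 4]{Al}, who solved the version for linear families, and by de Rancourt, Dodos and Tyros \cite[Problem 1.6]{RDT}, who proved uniformity properties of related extremal families.

Our proof gives no rate for $\delta_N$. It does not treat recurrence in degree three or more, other target groups, or DPHJ itself, in which one of the two sets must contain the other.

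\subsection{The method and its sources}

We start with a nearly extremal free set. Its indicator has substantial Fourier mass on quadratic forms of some bounded rank $r$. We cover almost all of $\Sym_N$ evenly by copies of $\Sym_k$ on which a fixed amount of this mass has moved to ranks below $r$. The amount does not depend on $k$, and this leads to a contradiction. The covering comes from a trichotomy: the mass is carried by a Gauss sum, by an asymptotically Gaussian function, or by an asymptotically Poisson family of affine subspaces.

Several ingredients have precedents. Comparing an extremal family with its restrictions is the approach of \cite{RDT}. The greedy covering in Lemma \ref{gauss} is modelled on the treatment of insensitive sets in \cite{Po}. Reduction to Gaussian behaviour was used for recurrence in product spaces in \cite{HHM}. Lemmas \ref{tensor} and \ref{bounded} are qualitative analogues of the global hypercontractivity results of \cite{EKL}. Moment expansions like \eqref{mean} are familiar from the theory of the Clifford group \cite{GNW}. We also quote two inverse theorems.

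\begin{thm}[{\cite[Theorem 1.1]{MT}; see also \cite{ABD,BDH}}]\label{stab}
For each $\eta>0$ there is $\eta'>0$ with the following property. Suppose that $a:\F^n\to\mathbb R$ satisfies $\sum_xa(x)^2=1$ and
\[
2^{-n}\sum_{s,t\in\F^n}\Big(\sum_x(-1)^{t\cdot x}a(x+s)a(x)\Big)^4\ge\eta .
\]
Then there are an affine subspace $H$ and a polynomial $Q:H\to\F$ of degree at most two with $|H|^{-1/2}\,|\sum_{x\in H}(-1)^{Q(x)}a(x)|\ge\eta'$.
\end{thm}

The statement in \cite{MT} allows a factor $i^{\ell(x)}$ with $\ell$ linear. It is removed by splitting $H$ according to the value of $\ell$.

Let $\mathcal E(S)$ denote the number of solutions of $s_1+s_2=s_3+s_4$ in $S$.

\begin{thm}[{Balog--Szemer\'edi--Gowers and Ruzsa; see \cite[Chapters 2 and 5]{TV}}]\label{BSG}
For each $\eta>0$ there is $K$ such that, if $S\subseteq\F^n$ is non-empty and $\mathcal E(S)\ge\eta|S|^3$, then some affine subspace $\mathcal T$ has $|\mathcal T|\le K|S|$ and $|S\cap\mathcal T|\ge|S|/K$.
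\end{thm}

The paper is organized as follows. Section 2 defines the coverings and states the key proposition. Section 3 contains the moment estimates, and Section 4 constructs the coverings. Section 5 proves Theorems A and C and Corollary D. Section 6 proves Theorem B.

\section{Cells and packings}

In Sections 2--5, $N$ tends to infinity along an infinite set, which we may thin out. Functions, matrices and sets may depend on $N$. Quadratic spaces (defined below), their subspaces, and parameters such as $k$ and $\epsilon$ do not. The symbols $\ll$, $\gg$, $O$ and $o$ refer to this limit. We put $V=\F^N$. Norms and inner products on $\Sym_N$ use the uniform probability measure $\PP$.

\subsection{Characters and quadratic spaces}

The characters of $\Sym_N$ are indexed by the quadratic forms $P(z)=\sum_{i\le j}P_{ij}z_iz_j$ on $V$:
\[
\chi_P(M)=(-1)^{\sum_{i\le j}P_{ij}M_{ij}},\qquad\text{so that}\qquad\chi_P(zz^T)=(-1)^{P(z)} .
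\]
The \emph{rank} of $P$ is the rank of its polar form $P(z+z')+P(z)+P(z')$. We write $\hat f(P)=\langle f,\chi_P\rangle$ and $f^{\ge r}=\sum_{\operatorname{rank}P\ge r}\hat f(P)\chi_P$.

A \emph{quadratic space} is a finite $\F$-vector space $E$ with a quadratic form $q$ whose polar form $b$ is nondegenerate. Its isometry group is $\mathrm O(E)$. We identify $c=(c_1,\dots,c_N)\in E^N$ with the linear map $z\mapsto cz=\sum z_ic_i$ from $V$ to $E$.

The form $q\circ c$ has rank $\dim E$ if $c$ is onto, and smaller rank otherwise. Two surjections give the same form exactly when they differ by an element of $\mathrm O(E)$. If $\E_z(-1)^{P(z)}\ne0$, then $P$ vanishes on the radical of its polar form. In that case $P=q\circ c$ for a surjection $c$ onto some quadratic space, and $|\E_z(-1)^{P(z)}|=2^{-\operatorname{rank}P/2}$.

\subsection{Packings}

A \emph{$k$-frame} is an $N\times k$ matrix $Z$ of rank $k$; we also write $Z$ for its column space. A \emph{$k$-cell} with frame $Z$ is a set
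\[
C=\{M+ZYZ^T:Y\in\Sym_k\}.
\]
We view $f|_C$ as a function of $Y$. Since $\chi_P(ZYZ^T)=\chi_{P\circ Z}(Y)$, restriction to a cell does not increase the rank of a character. The restriction of a free set to a cell is free. In particular $\delta_N$ is non-increasing.

A \emph{$k$-packing} is a family of $k$-cells with weights $\nu(C)>0$ such that
\[
\sum_C\nu(C)\,\E_Ch\le\E h\qquad\text{for all }h:\Sym_N\to[0,\infty).
\]
Its \emph{mass} is $\sum_C\nu(C)$. For example, disjoint cells with $\nu(C)=\PP(C)$ form a packing.

A function $g$ is \emph{$r$-reducible} if, for all $k$ and $\epsilon>0$, there are infinitely many $N$ for which some $k$-packing of mass at least $1-\epsilon$ satisfies $\sum_C\nu(C)\|(g|_C)^{\ge r}\|_2^2\le\epsilon$. The key step is the following.

\begin{prop}\label{key}
Let $E$ be a quadratic space of dimension $r>0$ and let $f:\Sym_N\to[0,1]$. For $c\in E^N$ put
\begin{equation}\label{af}
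a(c)=\hat f(q\circ c)\,\mathbf 1[c\text{ is onto}].
\end{equation}
If $\sum_ca(c)^2\gg1$, then along a subsequence there is an $r$-reducible $g$ with $\|g\|_2\ll1$ and $\langle f^{\ge r},g\rangle\gg1$.
\end{prop}

Two of our packings are built from weight functions.

\begin{lem}\label{weights}
Let $Z_1,\dots,Z_J$ be $k$-frames, and let $w_j:\Sym_N\to[0,\infty)$ be constant on each cell with frame $Z_j$. Suppose that $(w_1,\dots,w_J)$ converges in law to $(w_1^*,\dots,w_J^*)$, where $\E|J^{-1}\sum_jw_j^*-1|<\epsilon$. Then for large $N$ there is a $k$-packing of mass at least $1-2|\Sym_k|\epsilon$, each of whose cells has, for some $j$, frame $Z_j$ and $w_j>0$.
\end{lem}

\begin{proof}
Truncate the $w_j$ at a large constant. Then $w=J^{-1}\sum w_j$ satisfies $\E|w-1|<\epsilon$ for large $N$. For each $j$, give each cell $C$ with frame $Z_j$ the weight
\[
\frac{\PP(C)\,w_j(C)}{J\max(1,\max_Cw)} .
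\]
This is a packing, because $w/\max(1,w)\le1$. We have $1-1/\max(1,\max_Cw)\le\sum_{M\in C}(1-1/w(M))_+$, so the mass is at least $\E w-|\Sym_k|\,\E(w-1)_+$.
\end{proof}

\section{Preliminary estimates for arrays}

\subsection{Weyl operators}

An \emph{array on $E$} is an element $a$ of the real space $\ell^2(E^N)$, with counting measure. Put
\[
q_M(c)=\sum_iM_{ii}q(c_i)+\sum_{i<j}M_{ij}b(c_i,c_j),\qquad \Theta a(M)=\sum_ca(c)(-1)^{q_M(c)} .
\]
Thus $\Theta a=\sum_ca(c)\chi_{q\circ c}$. If $a'$ is an array on $E'$, then $a\otimes a'$ is an array on the orthogonal sum $E\oplus E'$, and $\Theta(a\otimes a')=\Theta a\cdot\Theta a'$.

For $\xi=(s,t)\in E^N\times E^N=E^{2N}$ define
\[
W_\xi a(c)=(-1)^{[t,c]}a(c+s),\qquad[t,c]=\sum_ib(t_i,c_i),\qquad\varphi_a(\xi)=\langle W_\xi a,a\rangle .
\]
Then $W_{s,t}W_{s',t'}=(-1)^{[t',s]}W_{s+s',t+t'}$. Let $\tr$ denote the trace divided by the dimension. The $W_\xi$ form an orthonormal basis for the inner product $\tr(B^TB')$.

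For a subspace $D\le E$, let $\mathcal W_D$ be the span of the $W_\xi$ with $\xi\in D^{2N}$, and set
\[
R_D(a)=\sum_{\xi\in D^{2N}}\varphi_a(\xi)W_\xi,\qquad\beta_a(D)=|D|^{-N}\sum_{\xi\in D^{2N}}\varphi_a(\xi)^2 .
\]
Expanding $aa^T$ in the basis $W_\xi$ shows that $R_D(a)$ is the average of $|E|^NW_\zeta aa^TW_\zeta^T$ over $\zeta\in(D^\perp)^{2N}$. So $R_D(a)$ is positive semidefinite, and
\begin{equation}\label{state}
\langle Ba,a\rangle=\tr(R_D(a)B)\quad(B\in\mathcal W_D),\qquad\beta_a(D)=|D|^{-N}\tr (R_D(a)^2),\qquad\beta_a(E)=\|a\|^4 .
\end{equation}

Call $D$ \emph{isotropic} if $b$ vanishes on $D\times D$. Then $q|_D$ is linear, but it need not vanish. For isotropic $D$, the map $\xi\mapsto W_\xi$ is a representation of $D^{2N}$. Each character $u$ of $D^{2N}$ gives an orthogonal projection
\[
\Pi_u=\Pi_{D,u}=|D|^{-2N}\sum_{\xi\in D^{2N}}u(\xi)W_\xi ,
\]
and
\begin{equation}\label{iso}
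R_D(a)=|D|^{2N}\sum_u\|\Pi_ua\|^2\,\Pi_u,\qquad\beta_a(D)=|D|^N\sum_u\|\Pi_ua\|^4 .
\end{equation}
For $D_0\le D$, the \emph{restriction of $u$ to $D_0$} means its restriction to $D_0^{2N}$.

We need these projections explicitly. For $y\in\Hom(D,V)$ and $s\in D^N$ put $y\cdot s=\sum_iy(s_i)_i$. Identify $u$ with the pair $(v,y)\in\Hom(D,V)^2$ for which $u(s,t)=(-1)^{y\cdot s+v\cdot t}$. Define $\bar c$ and $M\star v$ in $\Hom(D,V)$ by
\[
\bar c(e)=(b(e,c_i))_{i\le N},\qquad(M\star v)(e)=Mv(e)+q(e)\diag M .
\]
Direct calculation gives
\begin{align}
\Pi_ua(c)&=\mathbf 1[\bar c=v]\ \E_{s\in D^N}(-1)^{y\cdot s}a(c+s),\label{proj}\\
q_M(c+s)&=q_M(c)+(M\star\bar c)\cdot s\qquad(s\in D^N).\label{shift}
\end{align}
Hence $\Theta\Pi_ua$ vanishes outside the set
\[
\rho_u=\{M\in\Sym_N:M\star v=y\}.
\]

\subsection{Admissible arrays}

An array is \emph{admissible} if $\|\Pi_{D,u}a\|^2\ll|D|^{-N}$, uniformly over isotropic $D$ and characters $u$. The case $D=0$ says that $\|a\|\ll1$.

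If $D\cap D^\perp=0$, we may view $a$ as a matrix with rows indexed by $D^N$ and columns by $(D^\perp)^N$. A \emph{contraction of $a$ to $D$} is the image of a unit vector under this matrix.

\begin{lem}\label{basic}
Let $a$ be an admissible array on $E$ and let $D\le E$.
\begin{enumerate}
\item[(i)] $\|R_D(a)\|_{\rm op}\ll|D|^N$ and $\beta_a(D)\le\beta_a(D\cap D^\perp)\ll1$.
\item[(ii)] If $D\cap D^\perp=0$, then $\beta_a(D)$ is the sum of the fourth powers of the singular values of the matrix $a$. Each contraction $a'$ of $a$ to $D$ is admissible, and $\beta_{a'}(D_0)\le\beta_a(D_0)$ for $D_0\le D$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Write $D=D_1\oplus D_0$ with $D_0=D\cap D^\perp$. Then $\ell^2(E^N)=\ell^2(D_1^N)\otimes\ell^2((D_1^\perp)^N)$. In this decomposition $R_D(a)=\sum_uB_u\otimes\Pi_{D_0,u}$, with $B_u$ positive semidefinite of size $|D_1|^N$, and $R_{D_0}(a)=\sum_u\tr(B_u)\,I\otimes\Pi_{D_0,u}$. Now use $\|B_u\|_{\rm op}\le|D_1|^N\tr B_u$, its consequence $\tr (B_u^2)\le|D_1|^N(\tr B_u)^2$, and \eqref{iso}.

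(ii) Let $\varrho$ be the product of the matrix $a$ with its transpose. Then $R_D(a)=|D|^N\varrho\otimes I$, which gives the first claim. Since $a'a'^T\le\varrho$, we have $\langle Ba',a'\rangle\le\langle(B\otimes I)a,a\rangle$ for positive semidefinite $B$. Taking $B=\Pi_{D_0,u}$ gives admissibility. Taking $B=R_{D_0}(a')$ and using \eqref{state} and Cauchy--Schwarz gives the last claim.
\end{proof}

\begin{lem}\label{tensor}
Let $a$ and $a'$ be admissible arrays on $E$ and $E'$. If $\Delta\le E\oplus E'$ is isotropic and $\Delta_0=\Delta\cap E$, then
\begin{equation}\label{chain}
|\Delta|^N\|\Pi_{\Delta,u}(a\otimes a')\|^2\ll|\Delta_0|^N\|\Pi_{\Delta_0,u}a\|^2 .
\end{equation}
In particular $a\otimes a'$ is admissible. Moreover $|\E(\Theta a)^n|\ll1$ for each fixed $n$, with a bound depending only on $n$, $E$ and the admissibility constant.
\end{lem}

\begin{proof}
Let $D'$ be the projection of $\Delta$ to $E'$, so that $|\Delta|=|\Delta_0||D'|$. The operator
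\[
B=|\Delta|^{-2N}\sum_{(\xi,\xi')\in\Delta^{2N}}u(\xi,\xi')\varphi_a(\xi)W_{\xi'}\ \in\mathcal W_{D'}
\]
satisfies $\langle Bx,x\rangle=\|\Pi_{\Delta,u}(a\otimes x)\|^2$ and is positive semidefinite. Also $\tr B=|D'|^{-2N}\|\Pi_{\Delta_0,u}a\|^2$. By \eqref{state} and Lemma \ref{basic}(i), $\langle Ba',a'\rangle\ll|D'|^N\tr B$. This is \eqref{chain}.

Call a subspace \emph{singular} if $q$ vanishes on it. The form $q\circ c$ is zero exactly when the image of $c$ is singular. So inclusion--exclusion gives
\begin{equation}\label{mean}
\E\,\Theta a=\sum_{\Delta\text{ singular}}m_\Delta\,\ell_\Delta(a),\qquad\ell_\Delta(a)=\sum_{c\in\Delta^N}a(c).
\end{equation}
The integers $m_\Delta$ do not depend on $N$, and $m_\Delta=1$ for maximal $\Delta$. The indicator of $\Delta^N$ is fixed by $\Pi_{\Delta,1}$, where $1$ is the trivial character. Hence
\begin{equation}\label{ell}
\ell_\Delta(a)^2\le|\Delta|^N\|\Pi_{\Delta,1}a\|^2\ll1 .
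\end{equation}
Apply \eqref{mean} and \eqref{ell} to $a^{\otimes n}$.
\end{proof}

\begin{lem}\label{bounded}
For $f:\Sym_N\to[0,1]$, the array \eqref{af} is admissible.
\end{lem}

\begin{proof}
Fix an isotropic $D$ and $u=(v,y)$. Let $\Xi$ range over the cosets of $D^N$ on which $\bar c=v$ and which contain a surjection. We may assume that there is one. By \eqref{proj}, for any representatives $c_\Xi$,
\begin{equation}\label{cosets}
|D|^N\|\Pi_ua\|^2=\sum_\Xi\Big(\sum_{s\in D^N}(-1)^{y\cdot s}a(c_\Xi+s)\Big)^2 .
\end{equation}
On these cosets $q\circ(c+s)=q\circ c+\Lambda s$, where $(\Lambda s)(z)=q(sz)+z\cdot v(sz)$. The map $\Lambda$ is linear and does not depend on $c$. So translations by $D^N$ permute the fibres of $c\mapsto q\circ c$ on $\bigcup\Xi$.

A random element of $\Xi$ is onto with probability at least $1-|E|2^{-N}$. Thus, for large $N$, each fibre has a translate at least half of which consists of surjections. So each fibre has at most $2|\mathrm O(E)|$ elements. In particular $|\ker\Lambda|\ll1$.

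The function $\mathbf 1[c\text{ is onto}]$ is a fixed linear combination of the functions $\mathbf 1[c\in F^N]$ with $F\le E$. It therefore suffices to bound the right side of \eqref{cosets} with $a(c)$ replaced by $\hat f(q\circ c)\mathbf 1[c\in F^N]$. Only cosets meeting $F^N$ contribute, and we choose $c_\Xi\in F^N$. Put $K=(D\cap F)^N$ and
\[
\rho=\{M:\chi_{\Lambda s}(M)=(-1)^{y\cdot s}\text{ for all }s\in K\}.
\]
The inner sum equals $|K|\,\E[f\chi_{q\circ c_\Xi}\mathbf 1_\rho]$. If $\rho$ is non-empty, this is $|K\cap\ker\Lambda|\;\E_\rho[f\chi_{q\circ c_\Xi}]$. The characters attached to $\Xi$ and $\Xi'$ are orthogonal on $\rho$ unless $\Xi'$ meets the fibre of $c_\Xi$. For each $\Xi$ this happens for $O(1)$ cosets $\Xi'$. Parseval's identity on $\rho$ now bounds the sum by $O(\E_\rho f^2)=O(1)$.
\end{proof}

For isotropic $D$, call a set $S$ of characters of $D^{2N}$ \emph{spread} if, for each $D_0\le D$, only $O(|D/D_0|^N)$ members of $S$ have any given restriction to $D_0$. In particular $|S|\ll|D|^N$. Call $S$ \emph{strictly spread} if in addition this bound is $o(|D/D_0|^N)$, uniformly, whenever $0\ne D_0\ne D$.

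\begin{lem}\label{cut}
If $a$ is admissible and $S$ is spread, then $\Pi_Sa=\sum_{u\in S}\Pi_ua$ is admissible.
\end{lem}

\begin{proof}
Let $D'$ be isotropic and let $\Pi'=\Pi_{D',u'}$. Put $D_0=D\cap D'^\perp$, $D_0'=D'\cap D^\perp$ and $n=|D/D_0|=|D'/D_0'|$. The projection $\Pi''=\Pi_{D_0',u'}$ commutes with each $\Pi_u$. Since $\Pi_uW_\xi\Pi_u=0$ unless $\xi\in(D^\perp)^{2N}$, we have $\Pi_u\Pi'\Pi_u=n^{-2N}\Pi_u\Pi''$.

As $\Pi'$ commutes with $\mathcal W_{D_0}$, vectors $\Pi'\Pi_ua$ with different restrictions of $u$ to $D_0$ are orthogonal. Each restriction occurs $O(n^N)$ times in $S$. Therefore
\[
\|\Pi'\Pi_Sa\|^2\ll n^N\sum_u\|\Pi'\Pi_ua\|^2= n^{-N}\|\Pi''a\|^2\ll|D'|^{-N}.\qedhere
\]
\end{proof}

\section{Three constructions of packings}

\subsection{Gauss sums}

Let $H$ be a finite $\F$-vector space, $c:H\to E^N$ an affine map with linear part $\dot c$, and $Q:H\to\F$ a polynomial of degree at most two. All three may depend on $N$. Put
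\[
Q_M(x)=Q(x)+q_M(c(x)),\qquad\partial_hQ_M(x)=Q_M(x+h)+Q_M(x).
\]
Let $b_M$ be the polar form of $Q_M-Q_M(0)$, so that $b_M(h,\cdot)$ is the linear part of $\partial_hQ_M$.

\begin{lem}\label{gauss}
Suppose that $\E_M\dim\rad b_M\ll1$. For all $k$ and $\epsilon>0$, and all large $N$, there are disjoint $k$-cells of total measure at least $1-\epsilon$ with the following property. If $M$ lies in one of them, with frame $Z$, then
\begin{equation}\label{vanish}
\sum_{x:\,c(x)Z=\lambda}(-1)^{Q_M(x)}=0\qquad\text{for all }\lambda\in E^k\setminus\{0\}.
\end{equation}
In particular $\sum_x(-1)^{Q_M(x)}$ is constant on each of these cells.
\end{lem}

\begin{proof}
For a subspace $I\le V$ let
\[
H_I=\{h:\dot c(h)z=0\text{ for all }z\in I\},\qquad K_I(M)=\{h:b_M(h,H_I)=0\}.
\]
Then $\dim K_I(M)\le\dim\rad b_M+\dim E\dim I$. The \emph{$I$-state} of $M$ consists of the space $K_I(M)$ and the functions $\partial_hQ_M$, indexed by $h\in K_I(M)$. An \emph{$I$-class} is the set of all matrices with a given $I$-state.

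Say that a subspace $Z\le V$ is \emph{$I$-good for $M$} if, for all $e\in E$ and $z\in Z$, there is $h\in H_{I+Z}$ with
\begin{equation}\label{good}
\partial_hQ_M(x)=b(e,c(x)z)\qquad\text{for all }x\in H .
\end{equation}
This implies \eqref{vanish}: for suitable $e$ and $z$, the substitution $x\mapsto x+h$ changes the sign of the sum. We record three further properties.

\smallskip
$\bullet$ \emph{If $Z$ is $I$-good for $M$, then it is $I$-good for each $M'=M+ZYZ^T$, and $M'$ has the same $I$-state as $M$.}
We have $Q_{M'}(x)=Q_M(x)+q_Y(c(x)Z)$. So $\partial_hQ_{M'}=\partial_hQ_M$ for $h\in H_Z$, which proves the first claim. If $h'\in K_I(M)$ and $h$ is as in \eqref{good}, then $b(e,\dot c(h')z)=b_M(h,h')=0$. Thus $h'\in H_Z$, so $\partial_{h'}Q_{M'}=\partial_{h'}Q_M$ and $h'\in K_I(M')$. The reverse inclusion follows by symmetry.

\smallskip
$\bullet$ \emph{If $I+Z\le I'$, then the $I'$-state determines the $I$-state and whether $Z$ is $I$-good.}
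Indeed, $K_{I'}(M)$ contains $K_I(M)$ and every $h$ satisfying \eqref{good}.

\smallskip
$\bullet$ \emph{There is $n=n(k,E)$ such that, if $Z_0\le V$ has dimension $n$ and $K_I(M)\le H_{Z_0}$, then some $k$-dimensional $Z\le Z_0$ is $I$-good for $M$.}
For $z\in Z_0$ the functional $b(e,\dot c(\cdot)z)$ vanishes on $K_I(M)$. It therefore equals $b_M(h(e,z),\cdot)$ for some $h(e,z)\in H_I$, which we choose linear in $z$. A subspace $Z\le Z_0$ is $I$-good provided that
\[
\dot c(h(e,z))z'=0\quad\text{and}\quad\partial_{h(e,z)}Q_M(0)=b(e,c(0)z)\qquad(e\in E,\ z,z'\in Z).
\]
These conditions ask that boundedly many bilinear and quadratic forms vanish on $Z$. Choose a basis of $Z$ one vector at a time, each in a complement of the span of the earlier ones. Each step imposes $O_{k,E}(1)$ equations of degree at most two with no constant term. For $n$ large, the Chevalley--Warning theorem gives a non-zero solution.

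\smallskip
Now choose a constant $L$ with $\PP(\dim\rad b_M>L)\le\epsilon/2$. The set $B_0=\{M:\dim\rad b_M\le L\}$ is a union of $I_0$-classes, where $I_0=0$. Suppose that $B_j\subseteq B_0$ is a union of $I_j$-classes, where $I_j$ is spanned by the first $O(1)$ coordinate vectors. Let $I_{j+1}$ be obtained by adding the next $n+\dim E\,(L+\dim E\dim I_j)$ coordinate vectors.

For each $I_j$-class in $B_j$, choose one $Z_0\le I_{j+1}$ as in the third property. It has at most $2^{nk}$ subspaces of dimension $k$. So one of them, $Z$, is $I_j$-good for at least a $2^{-nk}$ fraction of the class. Remove all members of the class for which $Z$ is $I_j$-good. By the first property they form a union of cells with frame $Z$. By the second, the remaining set $B_{j+1}$ is a union of $I_{j+1}$-classes. Since $\PP(B_j)\le(1-2^{-nk})^j$, boundedly many steps suffice.
\end{proof}

\subsection{Gaussian limits}

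Write $\Gamma(a)=|E|^{-N}\sum_{\xi\in E^{2N}}\varphi_a(\xi)^4$. This is the quantity in Theorem \ref{stab}.

\begin{lem}\label{normal}
Let $E\ne0$, and let $a$ be an admissible unit array on $E$ supported on surjections. Suppose that $\Gamma(a)\to0$, and that $\beta_a(D)\to0$ whenever $0\ne D\ne E$. Then for all $k$ and $\epsilon>0$, and infinitely many $N$, there is a $k$-packing of mass at least $1-\epsilon$ on each of whose cells $g=\Theta a$ is within $\epsilon$ of a constant.
\end{lem}

\begin{proof}
$\bullet$ \emph{Translates of $g$ satisfy Wick's formula asymptotically.}
Let $Y_1,\dots,Y_n\in\Sym_N$. Then $g(\cdot+Y_i)=\Theta a_i$, where $a_i=(-1)^{q_{Y_i}}a$. Multiplication by $(-1)^{q_Y}$ conjugates $W_{s,t}$ to $\pm W_{s,t+sY}$ and permutes the projections $\Pi_{D,u}$. So each $a_i$ satisfies the hypotheses.

Expand $\E\prod_i\Theta a_i$ by \eqref{mean}. We claim that, for singular $\Delta\le E^{\oplus n}$, the term $\ell_\Delta=\ell_\Delta(\bigotimes a_i)$ tends to zero unless $\Delta$ is a direct sum of graphs of isometries over a perfect matching of the $n$ summands.

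If $\Delta=0$, then $\ell_\Delta=\prod a_i(0)=0$. Otherwise let $I$ be a minimal set of indices with $\Delta_I=\Delta\cap E^{\oplus I}\ne0$. By minimality, for each $i\in I$ the $i$th projection maps $\Delta_I$ isomorphically onto some $D_i\le E$. By \eqref{ell} and \eqref{chain},
\[
\ell_\Delta^2\ll|\Delta_I|^N\Big\|\Pi_{\Delta_I,1}\bigotimes_{i\in I}a_i\Big\|^2=|\Delta_I|^{-N}\sum_{\xi\in\Delta_I^{2N}}\prod_{i\in I}\varphi_{a_i}(\xi_i).
\]
If $|I|=1$, this is zero by \eqref{proj}, since $\bar c\ne0$ for surjective $c$. If $|I|\ge2$ and $D_i\ne E$, it is at most $(\beta_a(D_i)\beta_a(D_j))^{1/2}=o(1)$ for distinct $i,j\in I$, by Cauchy--Schwarz and $|\varphi_a|\le1$. If $|I|\ge3$ and $D_i=E$, H\"older's inequality bounds it by $|E|^{-N}\sum|\varphi_a|^3\le\Gamma(a)^{1/2}=o(1)$.

In the remaining case $\Delta_I$ is the graph of an isometry, and is its own orthogonal complement in $E^{\oplus I}$. Then $\Delta=\Delta_I\oplus\Delta_{I^c}$ and $\ell_\Delta$ factorizes. The claim follows by induction on $n$.

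The surviving $\Delta$ are maximal, so $m_\Delta=1$. Also $\E[\Theta a_i\Theta a_j]=\sum_{\sigma\in\mathrm O(E)}\sum_ca_i(c)a_j(\sigma c)$. Hence
\begin{equation}\label{wick}
\E\prod_i\Theta a_i=\sum_{\text{perfect matchings}}\ \prod_{\{i,j\}}\E[\Theta a_i\Theta a_j]+o(1).
\end{equation}

$\bullet$ \emph{Choice of frames.}
Pass to a subsequence along which $\|g\|_2\to\sigma$. If $\sigma=0$, most cells with any fixed frame will do. So assume $\sigma>0$.

Each line $D\le E$ is isotropic and proper. By \eqref{iso} and Cauchy--Schwarz,
\[
\sum_{c:\,\bar c=v}a(c)^2=\sum_y\|\Pi_{D,(v,y)}a\|^2\le\beta_a(D)^{1/2}=o(1)
\]
for every $v$. So if $c,c'$ are independent with law $a^2$, the map $(c,c'):V\to E\oplus E$ is onto with probability $1-o(1)$.

Fix $J$, and let $Z_1,\dots,Z_J$ be independent uniform $N\times k$ matrices. They are frames with probability $1-o(1)$. Regard $G_j(Y)=g(M+Z_jYZ_j^T)$, for $Y\in\Sym_k$, as random variables in $M$. Their covariances are
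\[
\E_M\,G_i(Y)G_j(Y')=\sum_P\hat g(P)^2\chi_{P\circ Z_i}(Y)\chi_{P\circ Z_j}(Y').
\]
If $(c,c')$ is onto, all the $cZ_j$ and $c'Z_j$ are independent and uniform in $E^k$. Also $\hat g(P)^2\le|\mathrm O(E)|\sum_{q\circ c=P}a(c)^2$. So each covariance has variance $o(1)$ as a function of the frames. Put $\gamma(Y)=\E_{\lambda\in E^k}(-1)^{q_Y(\lambda)}$. We can then fix frames for which the covariances tend to
\[
\sigma^2\gamma(Y+Y')\quad(i=j),\qquad\sigma^2\gamma(Y)\gamma(Y')\quad(i\ne j).
\]
By \eqref{wick} and the method of moments, $(G_j)_j$ converges in law to a centred Gaussian family $(G_j^*)_j$ with these covariances. The values $G_j^*(0)$ all equal one variable $X\sim\mathcal N(0,\sigma^2)$. The vectors $G_j^*-\gamma X$ are identically distributed, and are independent of each other and of $X$.

\smallskip
$\bullet$ \emph{Choice of weights.}
Write a vector $G$ indexed by $\Sym_k$ as $\bar G+G'$, where $\bar G$ is its mean. For $G=G_j^*$, the two parts are independent by stationarity, and $\bar G$ has variance $\sigma^2\E_Y\gamma(Y)\ge\sigma^2|E|^{-k}$.

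Let $h_1$ be the density of $\mathcal N(0,\sigma^2)$ with respect to the law of $\bar G$. Let $h_2\ge0$ be continuous and supported on $\{\|G'\|_\infty\le\epsilon'\}$, with $\E h_2(G')=1$. Put $w(G)=h_1(\bar G)h_2(G')$. After reweighting by $w$, the variable $G(0)$ is the sum of an $\mathcal N(0,\sigma^2)$ variable and an independent variable bounded by $\epsilon'$. Hence $\E[w(G_j^*)\mid X]\to1$ in $L^1$ as $\epsilon'\to0$.

By the conditional law of large numbers, $J^{-1}\sum_jw(G^*_j)\to\E[w(G_1^*)\mid X]$ in $L^1$ as $J\to\infty$. Choose $\epsilon'\le\epsilon$ small and then $J$ large, and apply Lemma \ref{weights} with $w_j=w(G_j)$.
\end{proof}

\subsection{Poisson limits}

Let $D\ne0$ be isotropic, and let $S$ be a set of characters of $D^{2N}$. A cell with frame $Z$ is \emph{adapted to $S$} if $Z^Tv=0$ for every $(v,y)\in S$ such that $\rho_{(v,y)}$ meets the cell. Call $S$ \emph{tame} if, for all $k$ and $\epsilon>0$ and infinitely many $N$, there is a $k$-packing of mass at least $1-\epsilon$ whose cells are adapted to $S$.

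\begin{lem}\label{structured}
Suppose that $S$ is spread and lies in an affine subspace $\mathcal T$ of $\Hom(D,V)^2$, with $|D|^N\ll|S|\le|\mathcal T|\ll|D|^N$. Then $S$ is tame.
\end{lem}

\begin{proof}
Choose a linear right inverse $v\mapsto c_v$ of the map $c\mapsto\bar c$. We apply Lemma \ref{gauss} to the quadratic space $E\oplus E$, with $H=\mathcal T\times D^N$ (after choosing an origin),
\[
c(v,y,s)=(c_v+s,c_v),\qquad Q(v,y,s)=y\cdot s .
\]
By \eqref{shift}, $Q_M=(y+M\star v)\cdot s$. Let $\mathcal T_0$ be the direction space of $\mathcal T$, and let $n_M$ count the $(v,y)\in\mathcal T_0$ with $y=Mv$. Then $|\rad b_M|=n_M^2|D|^N/|\mathcal T|$.

If $\ker v=D_0$, then $\PP(Mv=y)\ll|D/D_0|^{-N}$, and this probability is zero unless $y$ vanishes on $D_0$. The elements of $\mathcal T_0$ vanishing on $D_0$ form a subgroup. The set $S$ has density $\gg1$ in some coset of this subgroup and is spread, so the subgroup has $O(|D/D_0|^N)$ elements. Summing over $D_0$ gives $\E n_M\ll1$, so Lemma \ref{gauss} applies.

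The map $Z^Tv$ is a linear function of $\lambda=c(v,y,s)Z$. Sum \eqref{vanish} over the $\lambda$ for which it is non-zero. This gives $|D|^N\,\#\{u\in\mathcal T:M\in\rho_u,\ Z^Tv\ne0\}=0$, so the cells are adapted.
\end{proof}

\begin{lem}\label{poisson}
Suppose that $S$ is strictly spread, that $v$ is injective for each $(v,y)\in S$, and that $\mathcal E(S)=o(|D|^{3N})$. Then $S$ is tame.
\end{lem}

\begin{proof}
Put $d=\dim D$.

\smallskip
$\bullet$ \emph{A geometric description of the sets $\rho_u$.}
Let $\Omega=V\times\F\times V\times\F$. For $M\in\Sym_N$ with diagonal $t$, put
\[
L_M=\{(x,\kappa,Mx+\kappa t,\,t\cdot x):x\in V,\ \kappa\in\F\},\qquad\tilde M=\begin{pmatrix}M+tt^T&t\\t^T&0\end{pmatrix}.
\]
The map $M\mapsto\tilde M$ is the classical bijection onto the alternating matrices of size $N+1$. A point $(x,\kappa,y,\tau)$ lies in $L_M$ exactly when $\tilde M(x,\kappa+\tau)=(y,\tau)$.

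Let $\pr(x,\kappa,y,\tau)=(x,\kappa+\tau)$. Give $\Omega$ the quadratic form $x\cdot y+(\kappa+\tau)\tau$, whose polar form $\omega$ is nondegenerate. Call $U\le\Omega$ \emph{feasible} if the quadratic form vanishes on $U$ and $\pr$ is injective on $U$. For $\dim U=n$, counting alternating matrices gives
\[
\PP(U\le L_M)=p_n:=2^{\binom{n+1}2-n(N+1)}
\]
if $U$ is feasible, and $0$ otherwise. The linear maps
\[
\pi_Y(x,\kappa,y,\tau)=(x,\kappa,\,y+Yx+\kappa\diag Y,\,\tau+x\cdot\diag Y)
\]
form an action of $\Sym_N$ with $\pi_YL_M=L_{M+Y}$. They therefore preserve feasibility.

Let $\mathcal U$ be the family of all feasible subspaces of the form
\begin{equation}\label{U}
\{(v(e),q(e),y(e),\tau(e)):e\in D\},\qquad(v,y)\in S,\quad\tau\in\Hom(D,\F).
\end{equation}
If $u\in S$ and $M\in\rho_u$, then $L_M$ contains a member of $\mathcal U$ arising from $u$.

Call a family of feasible $d$-dimensional subspaces \emph{sparse} if:
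\begin{enumerate}
\item[(S1)] it has $O(2^{dN})$ members;
\item[(S2)] for $0<j<d$, each $j$-dimensional subspace lies in $o(2^{(d-j)N})$ members, uniformly;
\item[(S3)] the set $\mathcal B\subseteq\Omega^d$ of ordered bases of its members has $\mathcal E(\mathcal B)=o(2^{3dN})$.
\end{enumerate}
Sparseness is preserved by the maps $\pi_Y$ and by passing to subfamilies. It is also preserved by bounded unions, since $\mathcal E^{1/4}$ is subadditive. The family $\mathcal U$ is sparse: (S1) and (S2) hold because $S$ is strictly spread, and $\mathcal B$ is covered by $O(1)$ injective affine images of $S$. A sparse family also satisfies:
\begin{enumerate}
\item[(S4)] each non-zero vector lies in $\pr U$ for $o(2^{dN})$ members $U$, uniformly.
\end{enumerate}
For $d\ge2$ this follows from (S2) with $j=1$. For $d=1$ it follows from (S3), since a subset $X$ of a fibre of $\pr$ has $\mathcal E(X)\ge|X|^4/2^{N+1}$.

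\smallskip
$\bullet$ \emph{Factorial moments.}
We claim that sparse families $\mathcal V_1,\dots,\mathcal V_n$ satisfy
\begin{equation}\label{fact}
\sum_{\substack{U_i\in\mathcal V_i\\\text{distinct}}}\PP(U_1+\dots+U_n\le L_M)=\prod_i\big(p_d|\mathcal V_i|\big)+o(1).
\end{equation}
Let $\mathcal B$ be the set of ordered bases for their union.

First consider tuples whose sum is not direct and has dimension $l$. We show that there are $o(2^{lN})$ of them, so that they contribute $o(1)$. Choose the $U_i$ in turn. Each meets the sum of the earlier ones in one of $O(1)$ subspaces. So a step that raises the dimension by $j$ can be made in $O(2^{jN})$ ways, and in $o(2^{jN})$ ways if $0<j<d$.

Reorder so that $U_1,\dots,U_m$ is a minimal subfamily whose sum is not direct. We are done unless $U_m\le U_1\oplus\dots\oplus U_{m-1}$. In that case $m\ge3$, as the $U_i$ are distinct. By minimality, $U_m$ projects isomorphically onto each summand. Hence $U_1,\dots,U_m$ have ordered bases with sum zero. By Cauchy--Schwarz, the number of such $m$-tuples of bases is at most
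\[
|\mathcal B|^{m-3}\,|\mathcal B|^{1/2}\mathcal E(\mathcal B)^{1/2}=o(2^{(m-1)dN}),
\]
which is the required saving.

Next, by (S4), the spaces $\pr U_i$ are independent for all but $o(2^{ndN})$ tuples. When they are independent, $\sum U_i$ is feasible exactly when the $U_i$ are pairwise orthogonal. Since $p_{nd}=p_d^n2^{d^2\binom n2}$, it remains to show that the number of pairwise orthogonal tuples is $2^{-d^2\binom n2}\prod|\mathcal V_i|+o(2^{ndN})$.

Pass to ordered bases and expand the orthogonality conditions in characters. A non-trivial character couples some two bases through a $d\times d$ matrix of rank $j\ge1$. Fix the other bases and put this matrix in normal form. It then suffices to show that
\[
\sum_{x,x'\in\mathcal B}h(x)h'(x')(-1)^{\omega(x_1,x_1')+\dots+\omega(x_j,x_j')}=o(2^{2dN})\qquad\text{when }|h|,|h'|\le1 .
\]
If $j<d$, push $h$ and $h'$ forward to $\Omega^j$. By (S1) and (S2) the resulting functions have squared $\ell^2$ norms $o(2^{(2d-j)N})$. The sign matrix has operator norm $|\Omega|^{j/2}\ll2^{jN}$, so the bound follows. If $j=d$, H\"older's inequality bounds the sum by $|\mathcal B|^{3/4}(|\Omega|^d\mathcal E(\mathcal B))^{1/4}=o(2^{2dN})$. This proves \eqref{fact}.

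Consequently, for disjoint sparse families $\mathcal V$ such that each $p_d|\mathcal V|$ converges, the numbers of their members contained in $L_M$ converge in law to independent Poisson variables.

\smallskip
$\bullet$ \emph{Choice of frames.}
Fix $k$ and $J$, and let $Z_1,\dots,Z_J$ be independent uniform $N\times k$ matrices. The families $\mathcal U_j=\bigcup_{Y\in\Sym_k}\pi_{Z_jYZ_j^T}\,\mathcal U$ are sparse, uniformly in $Z_j$. For $U\in\mathcal U_j$ put
\[
\theta_j(U)=2^{dk}\,\mathbf 1[Z_j^Tx=0\text{ for all }(x,\kappa,y,\tau)\in U],
\]
and put $\theta_j(U)=1$ for all other $d$-dimensional subspaces. We claim that, for $i\ne j$,
\begin{equation}\label{orth}
p_d\sum_U(\theta_i(U)-1)(\theta_j(U)-1)\to0\quad\text{in probability.}
\end{equation}
The terms with $U\in\mathcal U$ have mean zero, since $v$ is injective. Two such terms are independent if the corresponding spaces $v(D)$ meet trivially. By (S4) this holds for all but $o(2^{2dN})$ pairs. So this part of the sum tends to zero in $L^2$.

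For the other terms, it suffices to fix $Z_i$, a matrix $Y$ and a member $U\in\mathcal U$ as in \eqref{U}, and to show that $U'=\pi_{Z_jYZ_j^T}U$ lies in $\mathcal U_i\setminus\mathcal U$ with probability $o(1)$. Condition on $Z_j^Tv$. Since $\diag(Z_jYZ_j^T)=Z_j\diag Y$, passing from $U$ to $U'$ changes $\tau$ in a determined way and adds $Z_j\lambda$ to $y$, where
\[
\lambda(e)=YZ_j^Tv(e)+q(e)\diag Y .
\]
If $\lambda=0$, then $U'\in\mathcal U$. If $\lambda$ has rank $l\ge1$, then $U'$ is uniform among $2^{l(N-d)}$ subspaces. These contain a common $(d-l)$-dimensional subspace and have the same image under $\pr$. Only $o(2^{lN})$ of them lie in $\mathcal U_i$, by (S2) if $l<d$ and by (S4) if $l=d$. This proves \eqref{orth}. Fix frames for which all the sums in \eqref{orth} tend to zero.

\smallskip
$\bullet$ \emph{Choice of weights.}
Put
\[
w_j(M)=\exp\Big(-p_d\sum_U(\theta_j(U)-1)\Big)\prod_{U\le L_M}\theta_j(U).
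\]
As $\theta_j$ is invariant under the maps $\pi_{Z_jYZ_j^T}$, the function $w_j$ is constant on cells with frame $Z_j$. Such a cell is adapted to $S$ if $w_j>0$ on it.

Split $\bigcup_j\mathcal U_j$ according to the values of $(\theta_1,\dots,\theta_J)$. Along a subsequence, the counts of these parts in $L_M$ have independent Poisson limits, so $(w_j)_j$ converges in law to some $(w_j^*)_j$. The Poisson generating function gives
\[
\E w_j^*=1,\qquad\E w_i^*w_j^*=\lim\exp\Big(p_d\sum_U(\theta_i(U)-1)(\theta_j(U)-1)\Big).
\]
Thus the $w_j^*$ are uncorrelated, and their variances are bounded independently of $J$. Take $J$ large and apply Lemma \ref{weights}.
\end{proof}

\section{Proof of Theorem A}

\subsection{Proof of Proposition \ref{key}}

The array $a$ is admissible by Lemma \ref{bounded}. Since $q\circ c$ has rank $r$ exactly when $c$ is onto,
\begin{equation}\label{dual}
\langle f^{\ge r},\Theta a'\rangle=\langle a,a'\rangle\qquad\text{for every array }a'\text{ on }E.
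\end{equation}
Pass to a subsequence along which all the $\beta_a(D)$ converge. We have $\beta_a(E)=\|a\|^4\gg1$, so there is a minimal non-zero $D$ with $\beta_a(D)\gg1$. By Lemma \ref{basic}(i), either $D\cap D^\perp=0$ or $D$ is isotropic.

\medskip
\emph{Case 1: $D\cap D^\perp=0$.}
By Lemma \ref{basic}(ii), the largest singular value of the matrix $a$ is $\gg1$. Normalizing the corresponding contraction gives an admissible unit array $a_1$ on $D$. It is supported on surjections, and $\beta_{a_1}(D_0)\to0$ for all non-zero proper $D_0\le D$.

We claim that, along a subsequence, there is an admissible unit array $\psi$ on $D$ such that $|\langle\psi,a_1\rangle|\gg1$ and $\Theta\psi$ satisfies the conclusion of Lemma \ref{normal}. If $\Gamma(a_1)\to0$, take $\psi=a_1$. Otherwise Theorem \ref{stab} gives, along a subsequence, an array $\psi=|H|^{-1/2}\mathbf 1_H(-1)^Q$ with $|\langle\psi,a_1\rangle|\gg1$.

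To see that this $\psi$ is admissible, let $D_0\le D$ be isotropic. The function $\varphi_\psi$ takes values in $\{0,\pm1\}$, and it equals $\pm1$ at $\xi$ exactly when $W_\xi\psi=\pm\psi$. So on $D_0^{2N}$ it is a character of a subgroup, extended by zero. Hence, for some $n$, $\|\Pi_{D_0,u}\psi\|^2$ equals $1/n$ for $n$ characters $u$ and vanishes for the others. Projecting $a_1$ onto these $n$ eigenspaces gives $1\ll\langle\psi,a_1\rangle^2\ll n|D_0|^{-N}$, as required.

The arrays $W_{0,t}\psi$ are admissible with the same constant. Let $c$ be the inclusion of $H$ in $D^N$. In the notation of Lemma \ref{gauss}, the evaluation of quadratic Gauss sums gives
\[
|\rad b_M|=\E_{t\in D^N}\big(\Theta W_{0,t}\psi(M)\big)^4 .
\]
So $\E_M|\rad b_M|\ll1$ by Lemma \ref{tensor}. Lemma \ref{gauss} now gives cells on which $\Theta\psi$ is constant, and the claim follows.

Let $a_2$ be the contraction of $a$ to $D^\perp$ defined by $\psi$. Put $g=\Theta(\psi\otimes a_2)=\Theta\psi\cdot\Theta a_2$. By Lemmas \ref{basic} and \ref{tensor}, $\|g\|_2\ll1$ and $\|\Theta a_2\|_2\ll1$. By \eqref{dual},
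\[
\langle f^{\ge r},g\rangle=\|a_2\|^2\gg\langle\psi,a_1\rangle^2\gg1 .
\]
All characters in $\Theta a_2$ have rank at most $\dim D^\perp<r$. On a cell where $\Theta\psi$ is within $\epsilon$ of a constant, we therefore have $\|(g|_C)^{\ge r}\|_2^2\le\epsilon^2\,\E_C(\Theta a_2)^2$. Summing over the packing shows that $g$ is $r$-reducible.

\medskip
\emph{Case 2: $D$ is isotropic.}
By \eqref{iso} and admissibility, there is a constant $\eta>0$ such that the set
\[
S=\{u:\|\Pi_ua\|^2\ge\eta|D|^{-N}\}
\]
satisfies $\|\Pi_Sa\|^2\gg1$. For each non-zero proper $D_0\le D$, delete from $S$ every $u$ with $\|\Pi_{D_0,u}a\|^2>\beta_a(D_0)^{1/2}|D_0|^{-N}$. By \eqref{iso}, this lowers $\|\Pi_Sa\|^2$ by at most $\beta_a(D_0)^{1/2}=o(1)$.

Afterwards, at most $\eta^{-1}\beta_a(D_0)^{1/2}|D/D_0|^N$ members of $S$ share a restriction to $D_0$. So $S$ is strictly spread, and $|D|^N\ll|S|\ll|D|^N$. Each $(v,y)\in S$ has $v$ injective, by \eqref{proj}, because $a$ is supported on surjections.

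If $\mathcal E(S)=o(|D|^{3N})$, then $S$ is tame by Lemma \ref{poisson}. Otherwise pass to a subsequence, apply Theorem \ref{BSG}, and replace $S$ by $S\cap\mathcal T$. The new set is tame by Lemma \ref{structured}. In both cases $\|\Pi_Sa\|^2\ge\eta|S||D|^{-N}\gg1$.

Put $g=\Theta\Pi_Sa$. Then $\|g\|_2\ll1$ by Lemmas \ref{cut} and \ref{tensor}, and $\langle f^{\ge r},g\rangle\gg1$ by \eqref{dual}. Let $C$ be an adapted cell with frame $Z$. Since $\Theta\Pi_ua$ is supported on $\rho_u$, only those $u=(v,y)$ with $Z^Tv=0$ contribute to $g|_C$. For such $u$, every $c$ in the support of $\Pi_ua$ has $\bar c=v$, so $cZ$ takes values in $D^\perp\ne E$. Thus $(g|_C)^{\ge r}=0$, and $g$ is $r$-reducible. \qed

\subsection{Proof of Theorem C}

Suppose that $\delta=\lim\delta_N>0$. For $[0,1]$-valued $f$ put
\[
\Phi(f)=\sum_{s\ge1}2^{-s}\|f^{\ge s}\|_2^2\in[0,1].
\]
Let $\Phi_j$ be the infimum of $\Phi(\mathbf 1_A)$ over all free sets $A\subseteq\Sym_n$ with $n\ge j$ and $\PP(A)\ge\delta-1/j$. The sequence $\Phi_j$ is non-decreasing; call its limit $\Phi_\infty$. Along a sequence $N\to\infty$, choose indicators $f$ of free sets with $\E f\to\delta$ and $\Phi(f)\to\Phi_\infty$.

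Freeness gives
\[
2^{-N}\E f=\E_{M,z}f(M)f(M+zz^T)=\sum_P\hat f(P)^2\,\E_z(-1)^{P(z)} .
\]
The term $P=0$ tends to $\delta^2$, and the other terms of rank zero vanish. The terms of rank above $R$ contribute at most $2^{-R/2}$ in absolute value. There are finitely many quadratic spaces of dimension at most $R$. Taking $R$ large, we see that along a subsequence the hypothesis of Proposition \ref{key} holds for some $E$.

Let $r=\dim E$ and let $g$ be given by the proposition. For a small constant $\theta>0$ there is $\eta_0>0$ with
\[
\|f^{\ge r}-\theta g\|_2^2\le\|f^{\ge r}\|_2^2-\eta_0 .
\]
Fix $k\ge j$ and a small $\epsilon>0$, and take a packing $\nu$ as in the definition of reducibility. Restriction does not increase ranks. So for every $s$,
\[
\sum_C\nu(C)\|(f|_C)^{\ge s}\|_2^2\le\sum_C\nu(C)\,\E_C(f^{\ge s})^2\le\|f^{\ge s}\|_2^2 .
\]
For $s=r$, the triangle inequality gives the better bound $(\|f^{\ge r}-\theta g\|_2+\theta\sqrt\epsilon)^2$. Hence there is $\eta>0$, independent of $j$ and $k$, such that for all small $\epsilon$
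\begin{equation}\label{drop}
\sum_C\nu(C)\Phi(f|_C)\le\Phi(f)-\eta .
\end{equation}

Each $f|_C$ is the indicator of a free set, so $\E_Cf\le\delta_k$. The packing inequality for $1-f$ gives $\sum_C\nu(C)\E_Cf\ge\E f-\epsilon$. By Markov's inequality, the cells with $\E_Cf<\delta-1/j$ have total weight at most $j(\delta_k-\E f+\epsilon)$. All other cells satisfy $\Phi(f|_C)\ge\Phi_j$. So \eqref{drop} yields
\[
\Phi_j-\epsilon-j(\delta_k-\E f+\epsilon)\le\Phi(f)-\eta
\]
for infinitely many $N$. Let $N\to\infty$, then $\epsilon\to0$, then $k\to\infty$, and finally $j\to\infty$. We obtain $\Phi_\infty\le\Phi_\infty-\eta$, a contradiction. \qed

\subsection{Deduction of Theorem A and Corollary D}

\begin{proof}[Proof of Theorem A]
Choose $N$ with $\delta_N<\delta/2$. Let $z_\gamma\in V$ be the indicator vector of $\gamma\subseteq[N]$. The matrices $z_\gamma z_\gamma^T$ with $1\le|\gamma|\le2$ form a basis of $\Sym_N$. So there is a homomorphism $\phi:\Sym_N\to\FF$ with $\phi(z_\gamma z_\gamma^T)=v(\gamma)$ for these $\gamma$. Both sides satisfy \eqref{VIP}, so by induction they agree for all non-empty $\gamma\subseteq[N]$.

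For $x\in X$ let $A_x=\{M:T^{\phi(M)}x\in A\}$. Its average density is $\mu(A)\ge\delta$. So $A_x$ has density at least $\delta/2$, and is not free, for a set of $x$ of measure at least $\delta/2$. By the pigeonhole principle there are $M$ and $\gamma\ne\emptyset$ with
\[
\mu\big(T^{-\phi(M)}A\cap T^{-\phi(M)-v(\gamma)}A\big)\ge c_\delta:=\frac{\delta}{2^{N+1}|\Sym_N|}.
\]
This proves the first assertion.

If $\{h:\mu(A\cap T^{-p(h)}A)\ge c_\delta\}$ were not syndetic, its complement would contain a translate of every finite set. It would then contain all finite sums of some sequence $(h_i)$. This contradicts the first assertion for $v(\alpha)=p(\sum_{i\in\alpha}h_i)$. Finally, a syndetic subset of an infinite group is infinite.
\end{proof}

\begin{proof}[Proof of Corollary D]
For (i), view the sets as $N\times N$ matrices. The family has density at least $\delta$ in some coset of $\Sym_N$, and $z_\gamma z_\gamma^T$ is the indicator of $\gamma\times\gamma$. Apply Theorem C.

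For (ii), take all symmetric matrices whose off-diagonal part is a graph of the family and whose diagonal has even weight. This set has density at least $\delta/2$. So two of its members differ by some $z_\gamma z_\gamma^T$, and $|\gamma|$ is even and non-zero.
\end{proof}

\section{The proof of Theorem B}

We use Razborov's random polynomial for the OR function \cite{Ra}. The half rotation, the passage to a weakly mixing system and the use of Gaussian systems follow \cite[Section 4 and Appendix B]{Z}.

Let $G\cong\FF$ have a basis indexed by the sets $\alpha\in\mathcal F$ with $|\alpha|\le d$. Define $p:\FF\to G$ by $p(\xi)=(\prod_{i\in\alpha}\xi_i)_\alpha$. This polynomial has degree $d$ and vanishes at zero. Let $\ell_1,\dots,\ell_d$ be independent uniform linear functionals on $\FF$. Expanding the product below gives a random linear functional $\Lambda$ on $G$ with
\[
\Lambda(p(\xi))=1+\prod_{i=1}^d(1+\ell_i(\xi)).
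\]
For each $\xi\ne0$ this is zero with probability exactly $2^{-d}$.

The first system is $(\Lambda,x)\mapsto(\Lambda,x+\Lambda(g)/2)$, with $x$ uniform in $\mathbb R/\mathbb Z$. For $\delta\le1/2$ and $\xi\ne0$, the set $\{x\in[0,\delta)\}$ meets its translate by $p(\xi)$ in measure exactly $\delta/2^d$.

The second system is the stationary Gaussian process $(X_g)_{g\in G}$ with $\E X_0X_g=\E(-1)^{\Lambda(g)}$. For $\xi\ne0$, the variables $X_0$ and $X_{p(\xi)}$ have correlation $2^{1-d}-1<0$. Choose $t$ with $\PP(X_0>t)=\delta$. The conditional probability of $X_{p(\xi)}>t$ is strictly decreasing in $X_0$, so $\PP(X_0>t,\,X_{p(\xi)}>t)<\delta^2$. The sum $X_0+X_{p(\xi)}$ has variance $2^{2-d}$. So for $t>0$,
\[
\PP(X_0>t,\,X_{p(\xi)}>t)\le\PP(X_0+X_{p(\xi)}>2t)\le e^{-2^dt^2/2}=\delta^{2^d-o(1)} .
\]

Take the product of the two systems, and for each $\delta$ use whichever set has the smaller intersection. Then take independent copies of this product indexed by $\FF$. Let $G$ act diagonally and let $\FF$ shift the copies. The resulting action of $G\times\FF\cong\FF$ is weakly mixing, because the shift is. The polynomial $(p,0)$, with the sets taken in one fixed copy, has the stated properties.

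For optimality, let $p$ be any polynomial as in the last assertion and let $\mu(A)=1/2$. Let $\sigma$ be the spectral measure of $2\cdot\mathbf 1_A-1$, which is a probability measure on the characters of $\FF$. Then
\[
\mu(A\cap T^{-p(\xi)}A)=\tfrac12\,\sigma\{\chi:\chi(p(\xi))=1\}.
\]
For each $\chi$, the indicator of $\{\xi\in\F^n:\chi(p(\xi))=1\}$ is a non-zero $\F$-polynomial of degree at most $d$. By the minimum distance of Reed--Muller codes, this set has density at least $2^{-d}$. So the average of $\mu(A\cap T^{-p(\xi)}A)$ over $\xi\in\F^n$ is at least $2^{-d-1}$. The contribution of $\xi=0$ tends to zero as $n\to\infty$. \qed

\end{document}
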